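\documentclass[11pt,oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\kk}{\Bbbk}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\n}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
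\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Optimal Lifting for Thin Groups at Almost All Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset\GL_n(\Z)$ be a finitely generated group whose Zariski closure is almost $\Q$-simple of dimension $D$, and which has $T^{\delta+o(1)}$ elements of norm at most $T$. We prove that for almost every modulus $q$, almost every element of $\Gamma \bmod q$ has a lift to $\Gamma$ of norm at most $q^{D/\delta+\epsilon}$. The exponent is optimal, and $\Gamma$ need not be a lattice. The same holds for word length, so for any fixed generating set the typical distance in almost all congruence Cayley graphs is asymptotically as small as the growth of $\Gamma$ permits. We also treat the action on projective spaces and Grassmannians. The main tool is a sharp zero estimate for balls in Zariski-dense groups.
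\end{abstract}

\maketitle

\section{Introduction}

Sarnak \cite{Sar} asked how large an integer matrix must be in order to have a prescribed reduction modulo $q$. For $\SL_n(\Z)$ and a typical residue the answer is now known. We write $\pi_q$ for reduction modulo $q$ and $\n{\cdot}$ for the operator norm.

\begin{thm}[\cite{Sar} for $n=2$; \cite{AB,JK} for square-free $q$; \cite{ABN}]\label{thm:lattice}
For every $\epsilon>0$, as $q\to\infty$, all but a proportion $o(1)$ of the elements of $\SL_n(\Z/q\Z)$ are of the form $\pi_q(\gamma)$ with $\gamma\in\SL_n(\Z)$ and $\n{\gamma}\le q^{1+1/n+\epsilon}$.
\end{thm}

The exponent is the one forced by the pigeonhole principle, and this phenomenon is called optimal lifting. The theorem was conjectured in this form by Kamber and Lavner \cite{KL}, who proved its analogue for the action of $\SL_3(\Z)$ on the projective plane. Its proofs rest on density estimates for automorphic forms, so they use the fact that $\SL_n(\Z)$ is a lattice.

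Strong approximation itself needs only Zariski density. The purpose of this article is to show that, for almost all moduli, the same is true of optimal lifting.

Throughout, $\Gamma\subset\GL_n(\Z)$ is a finitely generated group, and we assume that the identity component $G$ of its Zariski closure is semisimple and almost $\Q$-simple. Put $D=\dim G$ and $\Gamma_q=\pi_q(\Gamma)$. By strong approximation \cite{MVW,Nor,Wei},
\begin{equation}\label{eq:size}
|\Gamma_q|=q^{D+o(1)}.
\end{equation}
We call $\ell\colon\Gamma\to[0,\infty)$ a \emph{length function} if for some constant $C$ and all $\gamma,\gamma'\in\Gamma$,
\[
\ell(\gamma\gamma')\le\ell(\gamma)+\ell(\gamma')+C,\qquad \log\n{\gamma}\le C(\ell(\gamma)+1).
\]
Examples are $\log\n{\gamma}$, $\log(\n{\gamma}\n{\gamma^{-1}})$, and the word length for a finite generating set. Let
\[
B(R)=\{\gamma\in\Gamma:\ell(\gamma)\le R\},\qquad \delta=\lim_{R\to\infty}\frac{\log|B(R)|}{R}.
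\]
The limit exists and is positive and finite (Lemma~\ref{lem:limit}). For $\epsilon>0$, the set of residues with a short lift is
\[
Y_{q,\epsilon}=\pi_q\big(B((D/\delta+\epsilon)\log q)\big).
\]

\begin{thm}\label{thm:main}
Let $\Gamma$ be as above and let $\ell$ be any length function.
\begin{enumerate}
\item There is a set $\mathcal Q$ of positive integers, of natural density $1$, such that for every $\epsilon>0$ we have $|Y_{q,\epsilon}|=(1-o(1))|\Gamma_q|$ as $q\to\infty$ in $\mathcal Q$.
\item For every $\epsilon>0$ there is $c>0$ such that $|Y_{p,\epsilon}|\ge(1-p^{-c})|\Gamma_p|$ for all but $O(X^{1-c})$ primes $p\le X$.
\end{enumerate}
\end{thm}

By \eqref{eq:size}, no constant smaller than $D/\delta$ can work. We write $x\ll y$ or $x=O(y)$ when $|x|\le Cy$, where $C$ may depend on $\Gamma$, on $\ell$ and on the parameters that have been fixed.

For $\ell=\log\n{\cdot}$ the theorem gives lifts of norm at most $q^{D/\delta+\epsilon}$. For a non-elementary finitely generated subgroup of $\SL_2(\Z)$ whose limit set has dimension $\delta_\Gamma$, the exponent is $3/(2\delta_\Gamma)$, however small $\delta_\Gamma$ is. For the Apollonian group it is $6/\delta\approx4.595$. For $\mathrm{Sp}_{2g}(\Z)$ it is $(2g+1)/(g+1)$. For $\SL_n(\Z)$ we recover Theorem~\ref{thm:lattice} for almost all $q$, without automorphic forms.

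For word length we get a statement about graphs.

\begin{cor}\label{cor:cayley}
Let $S$ be a finite symmetric generating set of $\Gamma$, with exponential growth rate $\omega$. As $q\to\infty$ along a set of integers of density $1$, or along a set of primes of relative density $1$, almost all pairs of vertices in the Cayley graph of $\Gamma_q$ with respect to $\pi_q(S)$ are at distance $(1+o(1))\log_\omega|\Gamma_q|$. The diameter is at most $(2+o(1))\log_\omega|\Gamma_q|$.
\end{cor}

If $S$ consists of free generators and their inverses, then $\omega=|S|-1$. The typical distance is then asymptotically the least possible for an $|S|$-regular graph, as it is for Ramanujan graphs \cite{LP,Sard}. This applies for example to $\SL_2(\Fp)$ with the generators $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\a&1\end{smallmatrix}\right)$ for a fixed $a\ge2$. Graphs with fixed generators were studied numerically by Rivin and Sardari \cite{RS}.

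The method also applies to the projective action. Let $\Gr$ be the Grassmannian of $k$-dimensional subspaces of $n$-space, where $1\le k<n$.

\begin{thm}\label{thm:grass}
Let $\Gamma\subset\SL_n(\Z)$ be finitely generated and Zariski dense in $\SL_n$, and let $\ell$ be a length function. For every $\epsilon>0$ there is $c>0$ such that the following holds for all but $O(X^{1-c})$ primes $p\le X$. For all but a proportion $p^{-c}$ of the pairs $(x,y)\in\Gr(\Fp)^2$, there is $\gamma\in\Gamma$ with
\[
\gamma x=y,\qquad \ell(\gamma)\le\Big(\frac{k(n-k)}{\delta}+\epsilon\Big)\log p.
\]
\end{thm}

The constant is again optimal. For $\Gamma=\SL_3(\Z)$, $k=1$ and $\ell=\log\n{\cdot}$ it is the exponent $1/3$ of \cite{KL}.

For lattices, optimal lifting is deduced from an upper bound on the number of short elements in a congruence subgroup, or from an equivalent spectral estimate \cite{SX,GK,KL}. Our input is a statement in characteristic zero which involves no congruences. The degree of a regular function on $G$ means its least degree as a polynomial in the matrix entries.

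\begin{thm}\label{thm:zero}
For every $\epsilon>0$ and every large enough $R$, no nonzero regular function on $G$ of degree at most $e^{(\delta/D-\epsilon)R}$ vanishes on $B(R)\cap G$.
\end{thm}

The functions of degree at most $d$ form a space of dimension $\gg d^D$, so the exponent $\delta/D$ is sharp. The theorem produces a nonzero interpolation determinant, built from about $d^D$ elements of a ball of size $d^{D+o(1)}$. If these elements have many coincidences modulo $p$, then a very high power of $p$ divides the determinant. The size of the determinant allows this for only $d^{1+o(1)}$ primes. Taking $d$ slightly smaller than $p$, we find that for most $p$ the ball covers a set of size nearly $p^D$. Expansion then finishes the proof.

To prove Theorem~\ref{thm:zero} we cut an element into a bounded number of independent blocks. To each window of consecutive blocks we attach a subspace of the Lie algebra, the tangent space to the equations of low degree that it satisfies. This subspace grows when the window is extended on either side. If its dimension stays constant at an intermediate value, we can slide the window to a disjoint position without losing track of the subspace, which contradicts independence. Ramsey's theorem supplies, with positive probability, a sequence of blocks along which the sliding is possible.

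We now describe earlier work. Optimal lifting for lattices is put in a general framework in \cite{GK}. The action of $\SL_n(\Z)$ on flags is treated in \cite{Ass}, and the worst case is determined in \cite{KV}. For thin groups, expansion \cite{BG,BV,SGV,SG} gives lifts of length $O(\log q)$, with a constant that is not sharp. Explicit spectral gaps are known for Fuchsian groups with large limit set \cite{Gam,CM}; see \cite{Soa} for almost all primes under GRH, and \cite{Lut} for density estimates. We know of no earlier published case of optimal lifting for a thin group. Averaging over the modulus was used to find sharp mixing times for affine random walks on $\Z/q\Z$ in \cite{EV,BrV}.

Several of our ingredients are borrowed. The use of interpolation determinants follows \cite{BP,HB}. Intersecting translates of a hypersurface is the basis of the zero estimates of transcendence theory \cite{MW,Phi}. Those estimates concern commutative groups and require vanishing on a $D$-fold product set, a loss that we cannot afford when growth is exponential. The application of Ramsey's theorem to sliding windows appears in \cite{AF}, and the comparison of overlapping windows was suggested by the nested codes of \cite{RP}. Lemma~\ref{lem:alphabet} is a variant of constructions in \cite{AMS,Qui}.

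We do not know how to remove the exceptional moduli. Moreover, our main estimate holds with positive probability rather than with high probability. This is enough for lifting, but it does not give a density estimate, or cutoff for random walks.

\subsection*{Structure of the article}
In Section~\ref{sec:alphabet} we choose the blocks. In Section~\ref{sec:zero} we prove Theorem~\ref{thm:zero}, in a stronger form needed for composite moduli. In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:cayley}. Section~\ref{sec:grass} contains the proof of Theorem~\ref{thm:grass}.

\section{Choosing an Alphabet}\label{sec:alphabet}

We begin with two reductions. Adding a constant to $\ell$, we may assume that it is subadditive. The group $\Gamma^0=\Gamma\cap G$ has finite index in $\Gamma$, and multiplying by a coset representative changes lengths by $O(1)$. So $\Gamma^0$ has the same exponent $\delta$, and our theorems for $\Gamma^0$ imply those for $\Gamma$. We assume from now on that $\Gamma$ is Zariski dense in $G\subset\SL_n$.

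Let $\g$ be the Lie algebra of $G$ over $\Q$. It is simple, and a $\Gamma$-invariant subspace is an ideal, so $\Gamma$ acts irreducibly on $\g$.

An \emph{alphabet} is a nonempty finite multiset $\B$ of elements of $\Gamma$, called letters. We write $\bar w\in\Gamma$ for the product of a word $w\in\B^r$.

\begin{lem}\label{lem:alphabet}
Let $K\ge1$ and $\eta>0$. There is $C>0$ such that for every large $L$ there is an alphabet $\B$, with letters in $B(L+C)$, with the following properties.
\begin{enumerate}
\item[(a)] $|\B|\ge e^{-C\sqrt L}|B(L)|$.
\item[(b)] For $1\le r\le K$, each element of $\Gamma$ is the product of at most $e^{C\sqrt L}$ words in $\B^r$.
\item[(c)] If $H$ is a proper closed $\Q$-subgroup of $G$ and $g\in G(\Q)$, then at most $\eta|\B|$ letters lie in $gH$.
\end{enumerate}
\end{lem}

\begin{proof}
For $1\le j<n$ let $\mathcal A_j$ be the real algebra spanned by the operators $\wedge^j\gamma$, $\gamma\in\Gamma$. Since $G$ is semisimple, $\mathcal A_j$ is semisimple and its trace form is nondegenerate. Hence for every nonzero $M\in\mathcal A_j$ there is $\gamma\in\Gamma$ with $\tr((\wedge^j\gamma)M)\ne0$. In particular, $(\wedge^j\gamma)M$ is not nilpotent.

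Let $\mathcal S$ be the product of the unit spheres of the $\mathcal A_j$, and fix $N>D^2/\eta+D^2$. Given $(M_j)\in\mathcal S$, we choose $e_1,\dots,e_N\in\Gamma$ such that:
\begin{enumerate}
\item[(1)] $(\wedge^je_{i_1})M_j\cdots(\wedge^je_{i_r})M_j\ne0$ for all $j$, all $r\le K$ and all $i_1,\dots,i_r$;
\item[(2)] $e_i^{-1}e_{i'}$ has infinite order for $i\ne i'$;
\item[(3)] a nonzero function in the span of the matrix coefficients of $\Ad$ vanishes at fewer than $D^2$ of the $e_i$.
\end{enumerate}
Each requirement follows from finitely many nonempty Zariski-open conditions on $G^N$. For (1), nonemptiness is seen by taking all the $e_i$ equal to the element $\gamma$ above. For (2), the torsion in $\SL_n(\Z)$ has bounded order. For (3), the span has some dimension $v\le D^2$, and we require that any $v$ of the $e_i$ impose independent conditions on it. Since $G^N$ is irreducible and $\Gamma^N$ is dense in it, the choice is possible.

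By continuity, the norms of the products in (1) stay bounded below when each occurrence of $M_j$ is replaced, independently, by the $j$-th coordinate of a point in a small neighborhood of $(M_j)$. Cover the compact set $\mathcal S$ by finitely many such neighborhoods.

Let $\sigma(g)\in\R^n$ be the vector of logarithms of the singular values of $g$, in decreasing order. Its first $j$ coordinates sum to $\log\n{\wedge^jg}$, and $|\sigma(g)|\ll L$ for $g\in B(L)$. By the pigeonhole principle there are a vector $a$ and a set $B'\subset B(L)$ with $|B'|\gg L^{-n}|B(L)|$ such that $\sigma(g)=a+O(1)$ for $g\in B'$, and such that the points $(\wedge^jg/\n{\wedge^jg})_j$, $g\in B'$, lie in a single one of our neighborhoods. Take the $e_i$ attached to this neighborhood, and let $\B$ be the multiset of products $e_ig$ with $1\le i\le N$ and $g\in B'$. Then (a) holds, and
\begin{equation}\label{eq:cartan}
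\sigma(\bar w)=ra+O(1)\qquad(w\in\B^r,\ r\le K).
\end{equation}

For (b), consider the symmetric space $\SL_n(\R)/\SO(n)$, with base point $o$ and metric $\dist(go,g'o)=|\sigma(g^{-1}g')|$. It has nonpositive curvature. Let $w\in\B^r$ with $r\ge2$ have first letter $b$. Put $x=bo$ and $y=\bar wo$, and let $z$ be the point at a fraction $1/r$ of the way along the geodesic from $o$ to $y$. By \eqref{eq:cartan}, the distances $\dist(o,x)$, $\dist(x,y)$ and $\dist(o,y)$ are $|a|$, $(r-1)|a|$ and $r|a|$, up to $O(1)$. The comparison inequality gives
\[
\dist(x,z)^2\le\frac{r-1}{r}\dist(o,x)^2+\frac1r\dist(x,y)^2-\frac{r-1}{r^2}\dist(o,y)^2\ll L,
\]
because the terms in $|a|^2$ cancel. So $\bar w$ confines $bo$ to a ball of radius $O(\sqrt L)$. This leaves $e^{O(\sqrt L)}$ possibilities for $b\in\SL_n(\Z)$, and each occurs at most $N$ times in $\B$. Induction on $r$ proves (b).

For (c), fix the second factor of the letter. Conjugating $H$, we see that it suffices to show that at most $D^2$ of the $e_i$ lie in any coset $gH$. If $H$ is finite, this follows from (2). Otherwise its Lie algebra $\mathfrak h$ is a nonzero proper subspace of $\g$. Choose $0\ne\xi\in\mathfrak h$ and a nonzero linear form $\varphi$ vanishing on $\Ad(g)\mathfrak h$. The function $x\mapsto\varphi(\Ad(x)\xi)$ vanishes on $gH$, and it is nonzero by irreducibility. Now apply (3).
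\end{proof}

\begin{lem}\label{lem:limit}
The limit defining $\delta$ exists, and $0<\delta<\infty$.
\end{lem}

\begin{proof}
Elements of $B(R)$ have entries of size $e^{O(R)}$. Also, $\ell$ is at most a multiple of word length, and $\Gamma$ has exponential growth by the Tits alternative. So $R\ll\log|B(R)|\ll R$ for large $R$.

Let $C$ be given by Lemma~\ref{lem:alphabet} with $K=3$ and $\eta=1$, and put $\phi(L)=L^{-1}\log|B(L-2C)|$. For $r\in\{2,3\}$, products of $r$ letters from $B(L-C)$ lie in $B(rL-2C)$. So (a) and (b) give $\phi(rL)\ge\phi(L)-O(L^{-1/2})$. Iterating, $\phi(2^i3^jL)\ge\phi(L)-O(L^{-1/2})$ uniformly in $i,j\ge0$. The ratios of consecutive numbers of the form $2^i3^j$ tend to $1$, and $L\phi(L)$ is nondecreasing. Hence $\liminf\phi\ge\phi(L)-O(L^{-1/2})$ for every large $L$, and so $\liminf\phi\ge\limsup\phi$.
\end{proof}

\section{Proof of Theorem~\ref{thm:zero}}\label{sec:zero}

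The main part of the argument is combinatorial. We state it abstractly, since it will be used again in Section~\ref{sec:grass}.

Let $\ft$ be a vector space of dimension $m\ge1$ over a field $\kk$, on which $\Gamma$ acts by semilinear bijections. A \emph{marked set} is a subset $Z\subset\Gamma$ together with a hyperplane $V_Z(\gamma)\subset\ft$ for each $\gamma\in Z$. The reader may think of the smooth points of a hypersurface and their tangent spaces. For $u\in\Gamma$ we mark the translates of $Z$ by
\begin{equation}\label{eq:translates}
V_{u^{-1}Z}(\gamma)=V_Z(u\gamma),\qquad V_{Zu^{-1}}(\gamma)=uV_Z(\gamma u).
\end{equation}
Marked sets $Z_1,\dots,Z_k$ are \emph{transversal at $\gamma$} if they all contain $\gamma$ and $\bigcap_iV_{Z_i}(\gamma)$ has codimension $k$. A \emph{system with B\'ezout number $\Lambda$} is a family of marked sets, closed under both kinds of translation, in which any $m$ members are transversal at no more than $\Lambda$ elements of $\Gamma$.

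\begin{prop}\label{prop:sliding}
Let $K\ge m$ and $s\ge1$. There are $c_0,\eta_0,C_1>0$, depending only on $m,K,s$, with the following property. Let $\B$ be an alphabet such that:
\begin{enumerate}
\item[(i)] for $r\le K$, each element of $\Gamma$ is the product of at most $\kappa$ words in $\B^r$;
\item[(ii)] for all nonzero proper subspaces $W,W'\subset\ft$, at most $\eta_0|\B|$ letters $b$ satisfy $bW=W'$.
\end{enumerate}
For $1\le j\le s$, let $\theta_j\colon\Gamma\to\Theta_j$ be a homomorphism to a finite group, and let $\cF_j$ be a system with B\'ezout number $\Lambda_j$. Let $U_j\subset\Gamma$ be a set whose intersection with each fiber of $\theta_j$ is covered by at most $N_j$ members of $\cF_j$, where $N_j\ge1$. Assume that
\begin{equation}\label{eq:room}
|\Theta_j|\,\Lambda_j\,\kappa\,(2N_j)^{C_1}\le|\B|^{K-m+1}\qquad(1\le j\le s).
\end{equation}
Then a product of $K$ independent uniform letters lies outside $U_1\cup\dots\cup U_s$ with probability at least $c_0$.
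\end{prop}

\begin{proof}
We consider words of the $m$ lengths $r=r_0,\dots,K$, where $r_0=K-m+1$. Let $A\ge2$ be a large constant, to be chosen in terms of $m,K,s$. In the first two steps $j$ is fixed and is omitted from the notation.

\emph{Step 1: attaching a subspace to each word.} Put
\[
h_K=AN,\qquad h_r=h_{r+1}^{m+1}\quad(r_0\le r<K).
\]
By a \emph{fiber} in $\B^r$ we mean a nonempty set of the form $\Omega=\{w\in\B^r:\theta(\bar w)=y\}$. A \emph{chart of rank $k$} in $\Omega$ is a subset of $\Omega$ together with $Z_1,\dots,Z_k\in\cF$ which are transversal at $\bar w$ for every $w$ in the subset.

We partition each fiber greedily. For $k=m,m-1,\dots,1$ in turn, remove from the remaining words charts of rank $k$ and size at least $h_r^{-k}|\Omega|$, for as long as this is possible. The words that are left form one chart of rank $0$. The partition has at most $h_r^k$ charts of rank $k$. The \emph{rank} of a word $w$ is the rank of its chart, and we put
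\[
T(w)=\bigcap_iV_{Z_i}(\bar w)\subset\ft,
\]
where the $Z_i$ are the marked sets of that chart. The codimension of $T(w)$ is the rank of $w$. By construction, for $0\le k<m$:
\begin{equation}\label{eq:saturated}
\begin{gathered}
\text{a chart of rank $k+1$ consisting of words of $\Omega$ of rank at most $k$}\\
\text{has fewer than $h_r^{-k-1}|\Omega|$ elements.}
\end{gathered}
\end{equation}

\emph{Step 2: three properties of typical words.} First, in a fiber $\Omega\subset\B^K$, the words of rank $0$ whose product lies in a given member of $\cF$ form a chart of rank $1$. By \eqref{eq:saturated}, all but a proportion $N/h_K=1/A$ of the words $w\in\B^K$ satisfy
\begin{equation}\label{eq:top}
\bar w\in U\ \Longrightarrow\ T(w)\ne\ft.
\end{equation}

Second, the partition of $\B^{r_0}$ has at most $|\Theta|h_{r_0}^m$ charts of rank $m$, and each contains at most $\Lambda\kappa$ words. We have $h_{r_0}^m\le(AN)^{(m+1)^m}$. So if $C_1$ is large in terms of $A$ and $m$, then by \eqref{eq:room} all but a proportion $1/A$ of the words $w\in\B^{r_0}$ satisfy
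\begin{equation}\label{eq:bottom}
T(w)\ne0.
\end{equation}

Third, let $r_0\le r<K$ and let $u$ be a letter. We claim that each of the inclusions
\begin{equation}\label{eq:monotone}
T(w)\subset T(uw),\qquad T(w)\subset uT(wu)
\end{equation}
holds for all but a proportion $2m^3/A$ of the words $w\in\B^r$.

Fix a fiber $\Omega\subset\B^r$. The words $uw$ with $w\in\Omega$ lie in a single fiber of $\B^{r+1}$, and the charts in that fiber involve at most $m(m+1)h_{r+1}^m$ marked sets in total. Suppose that $w\in\Omega$ has rank $k$ and $T(w)\not\subset T(uw)$. Then $k<m$, and one of these marked sets $Z$ satisfies $u\bar w\in Z$ and $T(w)\not\subset V_Z(u\bar w)$. So the marked sets $Z_1,\dots,Z_k$ of the chart of $w$, together with $u^{-1}Z$, are transversal at $\bar w$. For a given chart of rank $k$ and a given $Z$, such words therefore form a chart of rank $k+1$, to which \eqref{eq:saturated} applies. The number of bad words in $\Omega$ is thus at most
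\[
\sum_{k=0}^{m-1}h_r^k\cdot m(m+1)h_{r+1}^m\cdot h_r^{-k-1}|\Omega|
\le\frac{2m^3}{h_{r+1}}|\Omega|\le\frac{2m^3}{A}|\Omega|.
\]
The second inclusion is proved in the same way, with $Zu^{-1}$ in place of $u^{-1}Z$.

\emph{Step 3: making the ranks constant.} Color a word of length $K$ by the list of the ranks of its initial segments of lengths $r_0,\dots,K$, for all $1\le j\le s$. There are at most $(m+1)^{ms}$ colors. By Ramsey's theorem there is $N_0=N_0(m,K,s)$ such that every sequence of $N_0$ letters has a subsequence of length $2K$ all of whose subsequences of length $K$ have the same color.

In a sequence of $N_0$ independent uniform letters, all subsequences of length $2K$ have the same distribution. So if $b_1,\dots,b_{2K}$ are independent uniform letters, then with probability at least $c_1=\binom{N_0}{2K}^{-1}$ the words $b_i\cdots b_{i+K-1}$, $1\le i\le K+1$, all have the same color. Call this event $\mathcal H$. On $\mathcal H$, for each $j$, the rank of a window of length $r\in[r_0,K]$ starting at a position $i\le K+1$ does not depend on $i$.

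Let $\mathcal T$ be the event that for every $j$:
\begin{itemize}
\item \eqref{eq:top} holds for $b_1\cdots b_K$, and \eqref{eq:bottom} holds for $b_1\cdots b_{r_0}$;
\item for $r_0\le r<K$ and $1\le i\le K$, the inclusions \eqref{eq:monotone} hold when the window $b_i\cdots b_{i+r}$ is obtained by extending a window of length $r$ on the left or on the right.
\end{itemize}
By Step 2, $\mathcal T$ fails with probability at most $s(2+4Km^4)/A$. Choose $A$ so that this is at most $c_1/4$.

\emph{Step 4: sliding the window.} Suppose that $\mathcal H$ and $\mathcal T$ occur, and that the product $b_1\cdots b_K$ lies in $U_j$. For this $j$, let $k_r$ be the common rank of the windows of length $r$. By \eqref{eq:top}, \eqref{eq:bottom} and \eqref{eq:monotone},
\[
m-1\ge k_{r_0}\ge k_{r_0+1}\ge\dots\ge k_K\ge1.
\]
There are $m$ terms, so $k_r=k_{r+1}$ for some $r$. Write $T_i=T(b_i\cdots b_{i+r-1})$ and $T_i^+=T(b_i\cdots b_{i+r})$. For $1\le i\le r+1$ we have $T_i\subset b_{i+r}T_i^+$ and $T_{i+1}\subset T_i^+$, and these spaces have the same dimension. Hence $T_i=b_{i+r}T_{i+1}$, and therefore
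\begin{equation}\label{eq:slide}
T_1=b_{r+1}\big(b_{r+2}\cdots b_{2r+1}T_{r+2}\big),\qquad 0\ne T_1\ne\ft.
\end{equation}

The space $T_1$ is a function of $b_1,\dots,b_r$, and the space in parentheses is a function of $b_{r+2},\dots,b_{2r+1}$. Condition on all the letters except $b_{r+1}$. By (ii), for given $j$ and $r$ the event \eqref{eq:slide} has probability at most $\eta_0$. Take $\eta_0=c_1/(4sm)$. Then the probability that $\mathcal H$ occurs and $b_1\cdots b_K\in\bigcup_jU_j$ is at most $c_1/4+c_1/4$. The proposition follows with $c_0=c_1/2$.
\end{proof}

To apply the proposition we must cover points on a possibly singular hypersurface by the smooth parts of a few hypersurfaces. For this we use the following theorem of Waldschmidt and Skoda \cite{Wal,Sko}. It also follows from \cite{ELS}.

\begin{thm}\label{thm:WS}
Let $E\subset\C^m$ be finite. If a nonzero polynomial of degree $d$ vanishes to order at least $2m$ at every point of $E$, then a nonzero polynomial of degree at most $d/2$ vanishes on $E$.
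\end{thm}

\begin{lem}\label{lem:smooth}
Let $\kk$ be a subfield of $\C$, and let $E\subset\kk^m$ be a finite set on which a nonzero polynomial of degree at most $d$ vanishes, where $d\ge2$. There are $O_m(\log d)$ polynomials over $\kk$, of degree at most $d$, such that at each point of $E$ one of them vanishes and has nonzero gradient.
\end{lem}

\begin{proof}
By linear algebra, polynomials vanishing on subsets of $E$ may be taken with coefficients in $\kk$. Let $f$ be the given polynomial. At a point where $f$ has order $e<2m$, some partial derivative of order $e-1$ vanishes and has nonzero gradient. There are $O_m(1)$ such derivatives. By Theorem~\ref{thm:WS}, the remaining points are zeros of a nonzero polynomial of degree at most $d/2$. Repeat the argument with this polynomial. After $O(\log d)$ steps no points remain.
\end{proof}

Fix $D$ matrix entries $t=(t_1,\dots,t_D)$ that are algebraically independent on $G$. The following is the form of Theorem~\ref{thm:zero} that we will use.

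\begin{prop}\label{prop:zero}
Let $K\ge D$ and $s\ge1$. There are $c_0,C>0$ such that for every large $L$ there is a probability measure $\mu$ on $B(KL+C)$ with the following property. For $1\le j\le s$, let $\theta_j\colon\Gamma\to\Theta_j$ be a homomorphism to a finite group, and let $d_j\ge D$ satisfy
\begin{equation}\label{eq:room2}
|\Theta_j|\,d_j^D(\log d_j)^Ce^{C\sqrt L}\le|B(L)|^{K-D+1}.
\end{equation}
For each $y\in\Theta_j$ let $f_{j,y}$ be a nonzero rational polynomial in $D$ variables, of degree at most $d_j$. Then
\[
\mu\big\{\gamma: f_{j,\theta_j(\gamma)}(t(\gamma))\ne0\text{ for all }1\le j\le s\big\}\ge c_0.
\]
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:sliding} with $\ft=\g$ and the adjoint action. Take $\B$ from Lemma~\ref{lem:alphabet} with $\eta=\eta_0$, and let $\mu$ be the law of a product of $K$ independent uniform letters. Condition (i) holds with $\kappa=e^{O(\sqrt L)}$. Condition (ii) follows from Lemma~\ref{lem:alphabet}(c), because the stabilizer of a nonzero proper subspace of $\g$ is a proper $\Q$-subgroup.

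Let $\cP_d$ be the space of regular functions on $G$ over $\Q$ of degree at most $d$. It is preserved by left and right translations, and by differentiation along left-invariant vector fields. For $F\in\cP_d$, let $dF_\gamma$ be the linear form $\xi\mapsto\frac{d}{d\tau}F(\gamma e^{\tau\xi})|_{\tau=0}$ on $\g$, and put
\[
Z_F=\{\gamma\in\Gamma:F(\gamma)=0,\ dF_\gamma\ne0\},\qquad V_{Z_F}(\gamma)=\ker dF_\gamma.
\]
The functions $x\mapsto F(ux)$ and $x\mapsto F(xu)$ give the marked sets $u^{-1}Z_F$ and $Z_Fu^{-1}$ of \eqref{eq:translates}. A point at which $D$ of these sets are transversal is an isolated common zero of $D$ functions on $G$. By B\'ezout's inequality, the sets $Z_F$ with $F\in\cP_d$ form a system with B\'ezout number $\deg(G)d^D$.

It remains to show that if $f\ne0$ has degree at most $d$, where $d\ge D$, then any finite set $E\subset\Gamma$ of zeros of $f\circ t$ is covered by $O(\log d)$ sets $Z_F$ with $F\in\cP_d$. Fix a basis $\xi_1,\dots,\xi_D$ of $\g$, and let $J(\gamma)=\det\big((dt_i)_\gamma(\xi_{i'})\big)$. This is a nonzero element of $\cP_D$. The points of $E$ where $J\ne0$ are covered by applying Lemma~\ref{lem:smooth} to $t(E)$ and composing with $t$.

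At any point of $G$, some iterated derivative of $J$ along the $\xi_i$ is nonzero, since $G$ is connected. All these derivatives lie in $\cP_D$, so those of order at most $\dim\cP_D$ span them. If $J(\gamma)=0$, take a derivative of least order which is nonzero at $\gamma$, and omit the last differentiation. The resulting function $F$ has $\gamma\in Z_F$, and only $O(1)$ functions arise in this way.

We may therefore take for $U_j$ the set of $\gamma$ in the support of $\mu$ with $f_{j,\theta_j(\gamma)}(t(\gamma))=0$, and $N_j\ll\log d_j$. For $C$ large enough, \eqref{eq:room2} and Lemma~\ref{lem:alphabet}(a) imply \eqref{eq:room}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
We may assume that $\epsilon<\delta/D$. Suppose that a nonzero function of degree at most $d=e^{(\delta/D-\epsilon)R}$ vanishes on $B(R)$. Its zero set in $G$ has dimension $D-1$ and degree at most $\deg(G)d$. Linear projections do not increase degree, so $t(B(R))$ lies in a hypersurface of degree at most $\deg(G)d$, which we may take to be rational.

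Choose $K$ with $\delta(K-D+1)/K>\delta-D\epsilon$. Apply Proposition~\ref{prop:zero} with $s=1$, trivial $\Theta_1$, and $L=(R-C)/K$. For large $R$ the inequality \eqref{eq:room2} holds, and we get a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first show that a measure on $\Gamma$ can concentrate modulo many primes only along a hypersurface of low degree.

\begin{lem}[Determinant Lemma]\label{lem:det}
Let $\nu$ be a probability measure on $\{\gamma\in\Gamma:\n{\gamma}\le H\}$, where $H\ge3$. Let $d\ge1$ be an integer, let $M=\binom{d+D}{D}$, and let $0<\alpha<1$. There are a nonzero rational polynomial $f$ of degree at most $d/\alpha$, and a set $\cE$ of $O(\alpha^{-1}d\log H)$ primes, such that for every prime $p\notin\cE$ and every $Y\subset\Gamma_p$ with $|Y|\le\alpha M$,
\[
\nu\{\gamma:f(t(\gamma))\ne0,\ \pi_p(\gamma)\in Y\}<3\alpha.
\]
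The implied constant depends only on $D$.
\end{lem}

\begin{proof}
Start with $U=\Gamma$. As long as there is a nonzero rational polynomial of degree at most $d$ in $t$ whose zeros in $U$ have measure at least $\alpha$, remove these zeros from $U$. The process stops after at most $1/\alpha$ steps. Let $f$ be the product of the polynomials used, so that at the end $U=\{f\circ t\ne0\}$.

Let $v(\gamma)\in\Z^M$ be the vector of monomials of degree at most $d$ in $t(\gamma)$. Sample $\gamma_1,\dots,\gamma_M$ independently from $\nu$. Define a set of indices $I$ inductively: $i\in I$ if $\gamma_i\in U$ and $v(\gamma_i)$ is not in the span of the vectors $v(\gamma_{i'})$ with $i'<i$, $i'\in I$. This span always lies in a hyperplane of $\Q^M$. By the stopping rule, the event that $\gamma_i\in U$ and $i\notin I$ has probability less than $\alpha$.

The matrix with rows $v(\gamma_i)$, $i\in I$, has rank $|I|$ over $\Q$. Write its rank modulo $p$ as $|I|-\rho_p$. Every maximal minor is divisible by $p^{\rho_p}$, and some maximal minor is nonzero. By Hadamard's inequality,
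\begin{equation}\label{eq:hadamard}
\sum_p\rho_p\log p\le M\big(d\log H+\tfrac12\log M\big)\ll Md\log H.
\end{equation}

Let $\cE$ be the set of primes for which the conclusion fails. Take $p\in\cE$ and a set $Y$ witnessing the failure. Congruent matrices give congruent rows, so
\[
\rho_p\ge|\{i\in I:\pi_p(\gamma_i)\in Y\}|-|Y|.
\]
The expectation of the right-hand side is at least $3\alpha M-\alpha M-\alpha M=\alpha M$. Taking expectations in \eqref{eq:hadamard} gives the bound on $|\cE|$.
\end{proof}

We now apply the lemma to the large prime factors of $q$, one at a time.

\begin{prop}\label{prop:growth}
Fix $0<\epsilon,\beta\le1/2$ and let $Q$ be large. For $q\le Q$, let $q^\sharp$ be the product of the distinct primes larger than $Q^\beta$ that divide $q$. For all but $O(Q^{1-\beta\epsilon}\log^2Q)$ integers $q\le Q$,
\begin{equation}\label{eq:growth}
\Big|\pi_q\Big(B\Big(\frac{(1+2\epsilon)D}{\delta}\log Q\Big)\Big)\Big|\gg(q^\sharp)^{D(1-\epsilon)}.
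\end{equation}
\end{prop}

\begin{proof}
Choose $K\ge D$ with $(1+\epsilon)(K-D+1)>K$, and put
\[
s=\lfloor1/\beta\rfloor,\qquad L=\frac{(1+\epsilon)D}{\delta K}\log Q.
\]
Let $c_0$ and $\mu$ be given by Proposition~\ref{prop:zero}, and let $\alpha=\min(1/D,c_0/(8s))$. For large $Q$ the measure $\mu$ is supported on the ball in \eqref{eq:growth}, whose elements have norm $Q^{O(1)}$. Also $|B(L)|^{K-D+1}\ge Q^{D+c}$ for a fixed $c>0$.

Let $a\le Q$ be a positive integer and let $P\le Q$ be a power of $2$. For each $y\in\Gamma_a$ whose fiber has positive measure, apply Lemma~\ref{lem:det} to $\mu$ conditioned on $\pi_a(\gamma)=y$, with $d=\lceil P^{1-\epsilon}\rceil$. We get a polynomial $f_{a,P,y}$ and a set of primes $\cE_{a,P,y}$. For the other $y$ put $f_{a,P,y}=1$. Call a prime $p\in[P,2P)$ \emph{bad for $a$} if
\[
\mu\{\gamma:p\in\cE_{a,P,\pi_a(\gamma)}\}>\alpha.
\]
By Markov's inequality there are $O(P^{1-\epsilon}\log Q)$ such primes.

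Discard every $q\le Q$ that is divisible by $ap$ for some $a$ and some prime $p>Q^\beta$ that is bad for $a$. The number of discarded integers is
\[
\ll\sum_{a\le Q}\ \sum_{P>Q^\beta/2}\frac{Q}{aP}\,P^{1-\epsilon}\log Q\ll Q^{1-\beta\epsilon}\log^2Q,
\]
where $P$ runs over powers of $2$.

Let $q$ be one of the remaining integers. We may assume that $q^\sharp=p_1\cdots p_r$ with $1\le r\le s$. Put $q_j=p_1\cdots p_j$ and $q_0=1$. Let $P_j$ be the power of $2$ with $P_j\le p_j<2P_j$, and put $d_j=\lceil P_j^{1-\epsilon}\rceil$ and $M_j=\binom{d_j+D}{D}$. Define
\[
F_j(\gamma)=f_{q_{j-1},P_j,\pi_{q_{j-1}}(\gamma)}(t(\gamma)).
\]
By \eqref{eq:size}, $|\Gamma_{q_{j-1}}|(d_j/\alpha)^D\le Q^{D+o(1)}$. So \eqref{eq:room2} holds for $\theta_j=\pi_{q_{j-1}}$ and the degrees $d_j/\alpha$. Proposition~\ref{prop:zero}, with one condition repeated if $r<s$, gives
\begin{equation}\label{eq:avoid}
\mu\{\gamma:F_j(\gamma)\ne0\text{ for all }j\le r\}\ge c_0.
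\end{equation}

Let $\mu_j(\gamma)$ be the $\mu$-measure of the residue class of $\gamma$ modulo $q_j$, so that $\mu_0=1$. Say that $\gamma$ is \emph{heavy at $j$} if $\mu_j(\gamma)>\mu_{j-1}(\gamma)/(\alpha M_j)$. Within one class modulo $q_{j-1}$, the elements that are heavy at $j$ occupy at most $\alpha M_j$ classes modulo $p_j$. Since $p_j$ is not bad for $q_{j-1}$, Lemma~\ref{lem:det} gives
\[
\mu\{\gamma:F_j(\gamma)\ne0,\ \gamma\text{ is heavy at }j\}\le\alpha+3\alpha.
\]
Together with \eqref{eq:avoid}, this shows that the elements which are not heavy at any $j$ have measure at least $c_0-4s\alpha\ge c_0/2$. For such an element, $\mu_r(\gamma)\le\prod_j(\alpha M_j)^{-1}$. The number of classes modulo $q^\sharp$ that meet the support of $\mu$ is therefore at least
\[
\frac{c_0}{2}\prod_{j=1}^r\alpha M_j\gg\prod_{j=1}^rd_j^D\gg(q^\sharp)^{D(1-\epsilon)}.
\]
As $q^\sharp$ divides $q$, the proposition follows.
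\end{proof}

To pass from a set of size $q^{D(1-O(\epsilon))}$ to almost all of $\Gamma_q$ we use expansion. Fix a finite symmetric generating set $S$ of $\Gamma$ that contains the identity.

\begin{thm}[Salehi Golsefidy \cite{SG}; see \cite{SGV} for square-free moduli]\label{thm:gap}
For every $k\ge1$ there is $0<\lambda_k<1$ with the following property. If $q$ divides the $k$-th power of a square-free integer, then the operator of averaging over $S$ has norm at most $\lambda_k$ on the functions of mean zero in $L^2(\Gamma_q)$.
\end{thm}

Let $q$ be such a modulus, let $\Gamma_q$ act transitively on a set $\Omega$, and let $E\subset\Omega$ be nonempty. The $r$-th power of the averaging operator sends $1_E/|E|$ to a function which vanishes outside $S^rE$, and whose squared $\ell^2$-distance from the constant $1/|\Omega|$ is at most $\lambda_k^{2r}/|E|$. Hence
\begin{equation}\label{eq:fill}
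\frac{|\Omega\setminus S^rE|}{|\Omega|}\le\lambda_k^{2r}\,\frac{|\Omega|}{|E|}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\epsilon_0>0$ be the parameter in the theorem. Fix $k$, $\epsilon$ and $\beta$, and let $Q$ be large. Call $q\in(Q/2,Q]$ \emph{regular} if it satisfies \eqref{eq:growth}, is not divisible by the $(k+1)$-th power of a prime, and has $q/q^\sharp\le Q^\epsilon$.

For regular $q$, the set $E\subset\Gamma_q$ in \eqref{eq:growth} has size $\gg Q^{D(1-2\epsilon)}$. By \eqref{eq:size}, $|\Gamma_q|/|E|\le Q^{3D\epsilon}$. Take $r=\lceil3D\epsilon\log Q/\log(1/\lambda_k)\rceil$ in \eqref{eq:fill}. We find that all but a proportion $Q^{-3D\epsilon}$ of $\Gamma_q$ has a lift of length at most
\[
\frac{(1+2\epsilon)D}{\delta}\log Q+r\max_{u\in S}\ell(u)=\Big(\frac D\delta+O_k(\epsilon)\Big)\log q.
\]
So if $\epsilon$ is small in terms of $\epsilon_0$ and $k$, then
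\begin{equation}\label{eq:regular}
|Y_{q,\epsilon_0}|\ge(1-q^{-3D\epsilon})|\Gamma_q|\qquad\text{for all regular }q.
\end{equation}

For part (2), take $k=1$ and $\beta=1/2$. All but $O(Q^{1-\epsilon/2}\log^2Q)$ primes in $(Q/2,Q]$ are regular, and we sum over dyadic ranges.

For part (1), note that $O(2^{-k}Q)$ integers $q\le Q$ are divisible by the $(k+1)$-th power of a prime. Moreover,
\[
\sum_{q\le Q}\log\frac{q}{q^\sharp}\le Q\sum_{p\le Q^\beta}\frac{\log p}{p}+Q\sum_{p}\sum_{e\ge2}\frac{\log p}{p^e}\ll Q(\beta\log Q+1).
\]
Hence the proportion of irregular integers in $(Q/2,Q]$ is $O(2^{-k}+\beta/\epsilon)+o(1)$, with an absolute implied constant. This can be made arbitrarily small by choosing first $k$, then $\epsilon$, and then $\beta$. By \eqref{eq:regular}, each of the sets
\[
\mathcal X_i=\{q:|Y_{q,1/i}|<(1-1/i)|\Gamma_q|\}
\]
has density zero. These sets increase with $i$. Choose $Q_1<Q_2<\cdots$ so that $|\mathcal X_i\cap[1,X]|\le X/i$ for all $X\ge Q_i$. The complement of $\bigcup_i\big(\mathcal X_i\cap[Q_i,Q_{i+1})\big)$ is the required set $\mathcal Q$.
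\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cayley}]
For word length, $\delta=\log\omega$. The upper bound on the typical distance follows from Theorem~\ref{thm:main} and \eqref{eq:size}. For primes, we use the diagonal argument just given to make the exceptional set independent of $\epsilon$. The lower bound is the pigeonhole principle. Finally, two balls which each contain more than half of the vertices must meet.
\end{proof}

\section{Optimal Lifting for the Action on Grassmannians}\label{sec:grass}

In this section $G=\SL_n$ and $m=k(n-k)=\dim\Gr$. We prove Theorem~\ref{thm:grass} by applying Proposition~\ref{prop:sliding} to the orbit of a generic point.

Let $z$ be an $(n-k)\times k$ matrix of indeterminates. Then $\kk=\Q(z)$ is the function field of $\Gr$, and it embeds in $\C$. Let $x\in\Gr(\kk)$ be the column span of $\left(\begin{smallmatrix}I\\z\end{smallmatrix}\right)$. There are Pl\"ucker coordinates $y_0,\dots,y_m$ such that the ratios $y_i/y_0$ are, up to sign, the coordinates on this affine chart. For $\gamma\in\Gamma$, let $y_i(\gamma x)\in\Z[z]$ be the corresponding minors of $\gamma\left(\begin{smallmatrix}I\\z\end{smallmatrix}\right)$. They have degree at most $k$, and $y_0(\gamma x)\ne0$.

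\begin{lem}\label{lem:grass}
Fix $\epsilon>0$, let $d$ be a large integer, and put $R=(1+\epsilon)(m/\delta)\log d$. No nonzero form of degree $d$ in $y_0,\dots,y_m$, with coefficients in $\kk$, vanishes at all the points $\gamma x$ with $\gamma\in B(R)$.
\end{lem}

\begin{proof}
Let $\ft$ be the tangent space to $\Gr$ at $x$, that is, the $m$-dimensional $\kk$-space of rational vector fields on $\Gr$. The group $G(\Q)$ acts on it semilinearly by push-forward.

Let $F(y;x)$ be a form of degree $d$ in all the Pl\"ucker coordinates of $y$, whose coefficients are rational functions of $x$. Let $Z_F$ be the set of $\gamma\in\Gamma$ such that $F(\cdot\,;x)$ vanishes at $\gamma x$ and has nonzero differential along $\Gr$ there. Mark $\gamma$ by the preimage in $\ft$, under the derivative of $\gamma$, of the kernel of this differential.

The form $F(uy;x)$ gives the marked set $u^{-1}Z_F$. The form $F(y;u^{-1}x)$ gives the marked set $Z_Fu^{-1}$, as the substitution $x=ux'$ shows. Only $\pm I$ can act trivially on $\Gr$, so the map $\gamma\mapsto\gamma x$ is at most two-to-one. The sets $Z_F$ therefore form a system with B\'ezout number $2\deg(\Gr)d^m$.

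Let $W$ be a nonzero proper subspace of $\ft$. The condition $gW=W$ amounts to polynomial identities in $z$ whose coefficients are polynomials in $g$. So the stabilizer of $W$ is a closed $\Q$-subgroup. If it were all of $G$, then by homogeneity $W$ would extend to an invariant subbundle of the tangent bundle. This is impossible, because the stabilizer of a point $V\in\Gr(\C)$ acts irreducibly on the tangent space $\Hom(V,\C^n/V)$. Thus Lemma~\ref{lem:alphabet}(c) implies condition (ii) of Proposition~\ref{prop:sliding}.

Choose $K\ge m$ with $(1+\epsilon)(K-m+1)>K$. Take the alphabet of Lemma~\ref{lem:alphabet} with $\eta=\eta_0$ and $L=R/K-C$, so that products of $K$ letters lie in $B(R)$. Suppose that a form as in the statement vanishes on $B(R)x$. Apply Lemma~\ref{lem:smooth} in the affine chart, and homogenize the resulting polynomials to degree $d$. This covers $B(R)$ by $O(\log d)$ sets $Z_F$. For $s=1$ and trivial $\Theta_1$, the left-hand side of \eqref{eq:room} is $d^{m+o(1)}$, while the right-hand side is at least $d^{m+c}$ for a fixed $c>0$. Proposition~\ref{prop:sliding} with $U_1=B(R)$ gives a contradiction.
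\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grass}]
Fix a small $\epsilon>0$. Let $Q$ be large, put $d=\lceil Q^{1-\epsilon}\rceil$ and $M=\binom{d+m}{m}$, and let $R$ be as in Lemma~\ref{lem:grass}. Then $R\le(m/\delta)\log Q$.

Let $v(\gamma)\in\Z[z]^M$ be the vector of monomials of degree $d$ in $y_0(\gamma x),\dots,y_m(\gamma x)$. By the lemma there are $\gamma_1,\dots,\gamma_M\in B(R)$ such that the matrix with rows $v(\gamma_i)$ has nonzero determinant $\Delta\in\Z[z]$. The degree of $\Delta$ is at most $kdM$, and its coefficients are at most $Q^{O(dM)}$ in absolute value.

Let $p^{e_p}$ be the largest power of $p$ that divides $\Delta$. Since $\sum_pe_p\log p\ll dM\log Q$, all but $O(d)$ primes $p\in(Q/2,Q]$ have $e_p<M/4$. Fix such a prime, and let $\Delta_p\in\Fp[z]$ be the reduction of $p^{-e_p}\Delta$. It is nonzero.

Let $a\in\Z^m$, and let $x_a\in\Gr(\Fp)$ be the point with coordinates $a \bmod p$. Suppose that there are fewer than $M/2$ distinct points among the $\gamma_ix_a$. Indices giving the same point have proportional rows modulo the ideal $\mathfrak m=(p,z-a)$. After row operations, more than $M/2$ rows have all their entries in $\mathfrak m$, so $\Delta\in\mathfrak m^{\lceil M/2\rceil}$. Expand $\Delta$ in powers of $z-a$. The coefficients of the monomials of degree at most $M/4$ are divisible by $p^{\lceil M/4\rceil}$. Therefore $\Delta_p$ vanishes to order more than $M/4$ at $a \bmod p$.

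By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, the orders of vanishing of $\Delta_p$ at the points of $\Fp^m$ sum to at most $kdMp^{m-1}$. So there are at most $4kdp^{m-1}$ such points $x_a$. The affine chart omits $O(p^{m-1})$ points of $\Gr(\Fp)$. Hence all but a proportion $O(Q^{-\epsilon})$ of the points $x'\in\Gr(\Fp)$ satisfy
\[
|B(R)x'|\ge M/2\gg Q^{m(1-\epsilon)}.
\]

For large $p$ we have $\Gamma_p=\SL_n(\Fp)$ by \cite{MVW}, so $\Gamma_p$ is transitive on $\Gr(\Fp)$. Apply \eqref{eq:fill} to $E=B(R)x'$, with $r=\lceil m\epsilon\log Q/\log(1/\lambda_1)\rceil$. All but a proportion $O(Q^{-m\epsilon})$ of $\Gr(\Fp)$ is then reached from $x'$ by an element of length at most $(m/\delta+O(\epsilon))\log p$. The theorem follows on taking $\epsilon$ small enough and summing over dyadic ranges.
\end{proof}

\end{document}
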